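\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\parag}[1]{\par\vspace{2mm}\noindent{\bf #1} }
\newcommand{\recall}[2]{\par\vspace{2mm}\noindent{\bf #1.} \emph{#2}\par}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sym}{\mathbb S}
\newcommand{\pts}{\mathcal P}
\newcommand{\lines}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ent}{\operatorname{Ent}}
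\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Sharp Szemer\'edi--Trotter Constructions Come from Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the constructions of Guth--Silier and Currier. Apart from a small fraction of its incidences, every nontrivial sharp example for the Szemer\'edi--Trotter theorem is covered by boundedly many projective copies of the plane over a number field. The field does not depend on the example or on its size, only on the constants involved. We give applications to generalized arithmetic progressions and to the discrete inverse Loomis--Whitney problem.
\end{abstract}

\section{Introduction}

The Szemer\'edi--Trotter theorem \cite{ST83} limits the number of \emph{$r$-rich} lines, those containing at least $r$ points of a given set. Equivalently, it limits the number $I(\pts,\lines)$ of point-line incidences.

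\begin{theorem}{\bf (Szemer\'edi and Trotter)}\label{th:ST}
A set $\pts$ of $n$ points in $\RR^2$ has $O(n^2/r^3+n/r)$ lines that are $r$-rich, for each $r\ge2$. There is a constant $C_0\ge1$ such that, for every set $\lines$ of $m$ lines,
\[ I(\pts,\lines)\le C_0\,(m^{2/3}n^{2/3}+m+n). \]
\end{theorem}

The \emph{inverse problem} asks for the structure of the examples that attain the mixed term. The classical ones, due to Erd\H os and to Elekes \cite{Elekes}, are integer grids, as are those of Sheffer and Silier \cite{SS}. Guth and Silier \cite{GS} found sharp examples built on $\ZZ[\sqrt k]$, and Currier \cite{Cur1,Cur2} extended them to all number fields and to products with unequal sides. For real numbers $\alpha_1=1,\alpha_2,\dots,\alpha_d$ that are linearly independent over $\QQ$, write
\[ A_N=\{x_1\alpha_1+\dots+x_d\alpha_d : x_i\in\ZZ,\ |x_i|\le N\}. \]

\begin{theorem}{\bf (Guth and Silier; Currier)}\label{th:GSC}
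If the $\ZZ$-span of the $\alpha_i$ is a ring, then $\pts=A_N^2$ has $\Omega(|\pts|^2/r^3)$ lines that are $r$-rich, for all $r$ up to a constant multiple of $|A_N|$. The constants depend on the $\alpha_i$.
\end{theorem}

Less is known in the other direction. Solymosi \cite{Sol} showed that sharp examples contain locally dense patterns, and there are structural results for lattices and some other Cartesian products \cite{DSS,SS}. Katz and Silier \cite{KS} related every nearly sharp example with $m=n$ to a recipe with $O(n^{1/3})$ parameters. The closest result to ours is by Currier, Solymosi and Yu \cite{CSY}. Building on \cite{DGOS}, they showed that a positive fraction of any sharp example has boundedly many degrees of freedom once its incidence graph is fixed. These results leave open whether a general sharp example has anything to do with number fields.

\parag{Our inverse theorem.}
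We show that it must. For a subfield $K\subset\RR$, a \emph{$K$-plane} is the image, under a real projective transformation, of the set of points and lines with homogeneous coordinates in $K$. It contains an incidence if it contains both the point and the line.

\begin{theorem}\label{th:main}
For every $\eta>0$ there are a number field $K\subset\RR$ and a constant $C$ with the following property. For any $n$ points and $m$ lines in $\RR^2$, there are at most $C$ $K$-planes which together contain all but at most
\[ \eta\, m^{2/3}n^{2/3}+C(m+n) \]
of the incidences.
\end{theorem}

No product structure is assumed, and no relation between $m$ and $n$. In terms of rich lines the result reads as follows.

\begin{corollary}\label{th:rich}
For every $c>0$ there are a number field $K_c\subset\RR$ and constants $r_0,\theta>0$ with the following property. If $n$ points have at least $cn^2/r^3$ $r$-rich lines for some integer $r_0\le r\le\sqrt n/r_0$, then one $K_c$-plane contains at least $\theta n$ of the points and $\theta n^2/r^3$ of these lines.
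\end{corollary}

Both ends of the range have to be excluded. Generic points are sharp for $r=2$, and $r$ generic points on each of $n/r$ lines are sharp for $r\ge\sqrt n$.

If the field may depend on the example, we get polynomial bounds.

\begin{theorem}\label{th:poly}
There is an absolute constant $C$ with the following property. Let $t\ge2$, and suppose that $n$ points and $m$ lines have $I\ge\max\{t^{-1}m^{2/3}n^{2/3},\,t^C(m+n)\}$ incidences. Then, for some number field $K\subset\RR$, one $K$-plane contains at least $t^{-C}I$ of them.
\end{theorem}

For instance, among $n^{4/3-\eta}$ incidences of $n$ points and $n$ lines, $n^{4/3-O(\eta)}$ are algebraic in suitable coordinates.

These theorems describe the field of a sharp example, but not which elements of the field occur. A complete classification would also bound the heights of the coordinates, and we do not prove such a bound. Our proof uses compactness and gives no explicit constants.

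\parag{Application to generalized arithmetic progressions.}
Theorem \ref{th:GSC} has the following converse.

\begin{corollary}\label{th:GAP}
Suppose that, along a sequence $N\to\infty$, the set $A_N^2$ has at least $c|A_N|^4/r^3$ $r$-rich lines, where $r\to\infty$ and $r=o(|A_N|)$. Then the $\QQ$-span of $\alpha_1,\dots,\alpha_d$ is a subfield of $K_c$.
\end{corollary}

So only finitely many fields, of all degrees together, allow a given constant in Theorem \ref{th:GSC}. In particular the constant of Guth and Silier must tend to zero as $k\to\infty$ through squarefree integers. Also, every real number field lies in some $K_c$, so no number field can be left out of Theorem \ref{th:main}.

\parag{Application to inverse discrete Loomis--Whitney.}
Guth and Silier \cite{GS} used their construction to produce sets of $n^2$ points with about $k$ projections of size $O(\sqrt k\,n)$. We show that all such sets are arithmetic.

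\begin{corollary}\label{th:LW}
For every $B$ there are a number field $K\subset\RR$ and constants $k_0,\theta>0$ with the following property. Suppose that $n^2$ points have projections of size at most $B\sqrt k\,n$ along $k$ directions, where $k_0\le k\le n^2/k_0$. Then, after an affine transformation, at least $\theta n^2$ of the points lie in $K^2$ and at least $\theta k$ of the slopes lie in $K\cup\{\infty\}$.
\end{corollary}

\parag{Outline of the proof.}
We reweight the incidences so that no further bounded reweighting makes the example noticeably sharper. Section \ref{sec:rigid} shows that every first-order motion of such a weighted example is projective on a large part of it. This gives Theorem \ref{th:poly}. In Section \ref{sec:inverse} we cut a sharp example into sharp cells of bounded size, which can involve only finitely many fields. We then pass from the cells back to the whole example through cross-ratios.

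Several ingredients are adapted from elsewhere. Balanced position is that of Kempf--Ness \cite{KN} and Forster \cite{For}, and a related scaling is used for rigidity in \cite{DGOS}. The passage between norm inequalities and entropy is as in \cite{CC}. Our perturbations are modeled on Eldan's stochastic localization \cite{Eld}, and Lemma \ref{lem:max} is a variant of Bony's maximum principle \cite{Bony}. Sets closed under joins and intersections are used in a similar way in \cite{CSY}.

\section{Background}

\textbf{Asymptotic notation} has its usual meaning, and subscripts show what the implied constants may depend on.

We work in the real projective plane. Points $p$ and lines $\ell$ are unit vectors of $\RR^3$ up to sign, and $(p,\ell)$ is a \emph{flag} (an incidence) if $p\cdot\ell=0$. \emph{Duality} exchanges $p$ and $\ell$. An invertible matrix $g$ acts by $p\mapsto gp/|gp|$ and $\ell\mapsto g^{-T}\ell/|g^{-T}\ell|$. A \emph{frame} is four points with no three collinear. A set containing no frame is covered by three lines.

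A \emph{configuration} is a finite nonempty set $\cI$ of flags. Let $\pts$ and $\lines$ be the points and lines occurring in it. We call $\cI$ \emph{$(c,R)$-sharp} if
\[ |\cI|\ge c\,(|\pts||\lines|)^{2/3}\qquad\text{and}\qquad|\cI|\ge R\,(|\pts|+|\lines|). \]
A subset with at least $\theta|\cI|$ flags is then $(\theta c,\theta R)$-sharp. If $S\subset\pts$ and $T\subset\lines$ have relative sizes $x$ and $y$, Theorem \ref{th:ST} gives
\begin{equation}\label{eq:ST}
|\cI\cap(S\times T)|/|\cI|\le C_0c^{-1}(xy)^{2/3}+C_0(x+y)/R.
\end{equation}
Any $D$ lines carry at most $|\pts|+D^2$ flags. Hence the points on a curve of degree $D$ carry at most $D|\lines|+|\pts|+D^2$ flags. The points on one line carry at most $|\lines|+|\pts|$.

We use four standard results.

\begin{theorem}{\bf (Guth and Katz \cite{GK})}\label{th:GK}
For a finite set $S\subset\RR^d$ and $D\ge1$ there is a nonzero squarefree polynomial of degree at most $D$ whose nonvanishing set is a union of $O_d(D^d)$ disjoint open cells, each containing $O_d(|S|/D^d)$ points of $S$.
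\end{theorem}

\begin{theorem}{\bf (Analytic cell decomposition \cite{BCR})}\label{th:cells}
Given finitely many rational polynomials on $\RR^d$, one can partition $\RR^d$ into finitely many connected analytic submanifolds, each containing a point with algebraic coordinates, on which all these polynomials have constant sign.
\end{theorem}

\begin{theorem}{\bf (A case of Dudley's packing bound \cite{Dud})}\label{th:Dud}
Fix a probability measure on the projective plane. A family of sets of the form $\{f>0\}$, with $f$ a quadratic form, whose pairwise symmetric differences have measure more than $\eta$, has $O_\eta(1)$ members. The bound does not depend on the measure.
\end{theorem}

\begin{theorem}{\bf (Furstenberg and Katznelson \cite{FK})}\label{th:FK}
Let $X\subset\ZZ^d$ be finite and $\theta>0$. For large $N$, every subset of $\{-N,\dots,N\}^d$ of density at least $\theta$ contains a set $a+tX$ with $t\ge1$ an integer.
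\end{theorem}

\section{Rigidity}\label{sec:rigid}

Let $\cF$ be the manifold of flags. Its tangent bundle $T\cF$ consists of the tuples $(p,u,\ell,w)$ with $(p,\ell)\in\cF$ and
\[ u\perp p,\qquad w\perp\ell,\qquad u\cdot\ell+w\cdot p=0, \]
where $(p,u)$ and $(\ell,w)$ are each taken up to sign. A \emph{deformation} of a configuration assigns a velocity $u$ to each point and $w$ to each line so that these equations hold on every flag. A $3\times3$ matrix $M$ gives the \emph{trivial} deformation
\[ u_M=Mp-(p\cdot Mp)p,\qquad w_M=-M^T\ell+(\ell\cdot M\ell)\ell. \]

Measures in this section are probability measures on $\cF$ or $T\cF$. On $T\cF$, ``the point'' means $(p,u)$ and ``the line'' means $(\ell,w)$. We write $\EE_p$ and $\EE_\ell$ for conditional expectation given the point and given the line. A measure $\mu$ is \emph{$\delta$-hypercontractive} if
\[ \EE[FG]\le\|F\|_{3/2}\|G\|_{3/2}+\delta \]
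for all $[0,1]$-valued functions $F$ of the point and $G$ of the line. When $\delta=0$ we say \emph{hypercontractive}. A sequence is \emph{asymptotically hypercontractive} if we can take $\delta\to0$ along it. Its weak limits are then hypercontractive, since it suffices to test continuous $F,G$. Finally, $\mu$ is \emph{$\delta$-diffuse} if $\mu(p\perp e)\le\delta$ and $\mu(\ell\perp e)\le\delta$ for all unit vectors $e$.

The goal of this section is the following statement.

\begin{proposition}\label{th:rigid}
There is an absolute constant $0<\delta\le1/10$ with the following property. Let $\mu$ be a finitely supported, $\delta$-hypercontractive, $\delta$-diffuse measure on $\cF$. Then for every deformation of its support there is a matrix $M$ with $\mu(u=u_M)\ge1/2$.
\end{proposition}

\parag{Entropy.}
A \emph{density} is a positive function $\rho$ with $\EE\rho=1$. Put $\Ent\rho=\EE[\rho\log\rho]$ and
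\begin{align*}
\Psi_\mu(\rho)&=3\Ent\rho-2\Ent\EE_p\rho-2\Ent\EE_\ell\rho,\\
Q_\mu(h)&=3\|h\|_2^2-2\|\EE_ph\|_2^2-2\|\EE_\ell h\|_2^2.
\end{align*}
If $\tau$ is a bounded density for $\rho\mu$, and $h$ is bounded with mean zero, then
\begin{equation}\label{eq:chain}
\Psi_\mu(\rho\tau)=\Psi_\mu(\rho)+\varphi(\tau-1)+\Psi_{\rho\mu}(\tau),\qquad
\Psi_\mu(1+sh)=\tfrac{s^2}2Q_\mu(h)+O(|s|^3\|h\|_\infty^3)
\end{equation}
for small $s$. Here $\varphi(f)=\EE[f\rho\,(3\log\rho-2\log\EE_p\rho-2\log\EE_\ell\rho)]$ is linear in $f$.

\begin{lemma}\label{lem:ent}
Let $\mu_j$ be asymptotically hypercontractive, and let $\rho_j$ be densities bounded in $L^4(\mu_j)$. Then $\Psi_{\mu_j}(\rho_j)\ge-o(1)$. If $\Psi_{\mu_j}(\rho_j)\to0$, then $\rho_j\mu_j$ is asymptotically hypercontractive.
\end{lemma}

\begin{proof}
We omit the index $j$. The functions $F=(\EE_p\rho)^{2/3}$ and $G=(\EE_\ell\rho)^{2/3}$ have norm one in $L^{3/2}$ and are bounded in $L^6$. Truncating them at height $H$ gives $\EE[FG]\le1+H^2o(1)+O(H^{-2})$. By Jensen's inequality,
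\[ -\tfrac13\Psi_\mu(\rho)=\EE[\rho\log(FG/\rho)]\le\log\EE[FG]\le o(1). \]

Now suppose $\Psi_\mu(\rho)\to0$. Let $\nu=\rho\mu$ and let $\tau$ be uniformly bounded densities for $\nu$. Apply the first part to $\rho(1+s(\tau-1))$. By \eqref{eq:chain}, $s\varphi(\tau-1)\ge-O(s^2)-o(1)$ for small $s$ of either sign, so $\varphi(\tau-1)\to0$. The first part applied to $\rho\tau$ now gives $\Psi_\nu(\tau)\ge-o(1)$.

Take functions $F$ of the point and $G$ of the line with uniformly bounded logarithms and norm one in $L^{3/2}(\nu)$. Put $Z=\int FG\,d\nu$ and $\tau=FG/Z$. Jensen's inequality for $\nu$ gives $\int\tau\log F^{3/2}\,d\nu\le\Ent\EE_p\tau$, and likewise for $G$. So $3\log Z\le-\Psi_\nu(\tau)\le o(1)$. General $F,G$ reduce to this case by adding a small constant and rescaling.
\end{proof}

The lemma applies to constant sequences. Thus a hypercontractive $\mu$ has $\Psi_\mu\ge0$ on bounded densities, and $\rho\mu$ is hypercontractive at each zero $\rho$. By \eqref{eq:chain} and approximation, $Q_\mu(h)\ge0$ for all $h\in L^2$ of mean zero.

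\parag{Balanced position.}
Let $\Sym$ be the five-dimensional space of traceless symmetric matrices, with $\langle A,B\rangle=\tr AB$. For a flag put $q=p\times\ell$, $\pi=pp^T$, $\lambda=\ell\ell^T$, and
\[ \xi=\pi-\lambda,\qquad\zeta=\pi-qq^T=2\pi+\lambda-\Id,\qquad\zeta^*=\lambda-qq^T=2\lambda+\pi-\Id. \]
A superscript $g$ means that the flag is first moved by $g$. On $T\cF$ a dot denotes the derivative along $(u,w)$, so $\dot\pi=up^T+pu^T$. We call $\mu$ \emph{balanced} if $\EE\xi=0$.

\begin{lemma}\label{lem:bal}
If $\mu$ is finitely supported and $\frac1{10}$-diffuse, then $\EE\xi^g=0$ for some $g\in SL_3(\RR)$.
\end{lemma}

\begin{proof}
By compactness there is $\eta>0$ such that $\mu(|p\cdot e|<\eta)$ and $\mu(|\ell\cdot e|<\eta)$ are at most $\frac1{10}$ for all unit $e$. Let $\kappa$ be the ratio of the largest and smallest singular values of $g$. Then $|gp||g^{-T}\ell|$ is always at least $1/\kappa$, and is at least $\eta^2\kappa$ with probability at least $\frac45$. So $\EE\log(|gp||g^{-T}\ell|)$ tends to infinity with $\kappa$ and attains a minimum. Its derivative along $e^{sB}g$ is $\langle\EE\xi^g,B\rangle$.
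\end{proof}

The next identity is where the exponent $2/3$ is critical.

\begin{lemma}\label{lem:id}
Every measure satisfies
\begin{equation}\label{eq:id}
Q_\mu(\xi)=-\tfrac12\|\EE_\ell\zeta\|_2^2-\tfrac12\|\EE_p\zeta^*\|_2^2.
\end{equation}
If $\mu$ is balanced and hypercontractive, then $\EE_\ell\zeta=\EE_p\zeta^*=0$. If moreover $\mu$ lives on $T\cF$, $u$ and $w$ are square integrable, and $\EE\dot\xi=0$, then also $\EE_\ell\dot\zeta=0$.
\end{lemma}

\begin{proof}
We have $|\xi|^2=2$ and the orthogonal decomposition $\xi=\frac12\zeta-\frac32(\lambda-\Id/3)$. Hence $\|\EE_\ell\xi\|_2^2=\frac14\|\EE_\ell\zeta\|_2^2+\frac32$. This and its dual give \eqref{eq:id}. The second claim follows from $Q_\mu(\xi)\ge0$.

For the third, put $s=\EE(u\cdot\ell)^2=\EE(w\cdot p)^2$. The second claim gives $\EE|u|^2=\EE|w|^2=2s$. So $\|\dot\pi\|_2^2=\|\dot\lambda\|_2^2=4s$ and $\EE\langle\dot\pi,\dot\lambda\rangle=-2s$. It follows that $\|\dot\xi\|_2^2=12s$ and $\EE\langle\dot\zeta,\dot\lambda\rangle=0$, whence $\|\EE_\ell\dot\xi\|_2^2=\frac14\|\EE_\ell\dot\zeta\|_2^2+9s$. Thus \eqref{eq:id} holds with dots, while $Q_\mu(\dot\xi)\ge0$.
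\end{proof}

By \eqref{eq:chain}, \eqref{eq:id} and Lemma \ref{lem:ent}, a balanced asymptotically hypercontractive sequence satisfies
\begin{equation}\label{eq:approx}
\|\EE_\ell\zeta\|_2+\|\EE_p\zeta^*\|_2\to0.
\end{equation}

Suppose that $g=g(\rho)$ balances $\rho\mu$. Let $\xi_1,\dots,\xi_5$ be the coordinates of $\xi$ in an orthonormal basis. For a function $\Theta$ of densities, define
\[ \Delta\Theta(\rho)=\sum_{i=1}^5\frac{d^2}{ds^2}\Big|_{s=0}\Theta\big(\rho(1+s\xi_i^{g})\big). \]
At a local minimum $\Delta\Theta\ge0$. On the other hand, \eqref{eq:chain} and \eqref{eq:id} show that always
\begin{equation}\label{eq:super}
\Delta\Psi_\mu\le0.
\end{equation}

\parag{Stable measures.}
Let $\mu$ be balanced and hypercontractive, and define $\cC$ on $\Sym$ by $\cC A=\EE[\langle\xi,A\rangle\xi]$. For $B\in\Sym$, let $\partial_B$ be the derivative at $s=0$ of the action of $e^{sB}$:
\[ \partial_B\pi=B\pi+\pi B-2\pi B\pi,\qquad\partial_B\lambda=-(B\lambda+\lambda B-2\lambda B\lambda). \]
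Put $a=\langle\pi,B\rangle$ and $b=-\langle\lambda,B\rangle$. Lemma \ref{lem:id} gives $\EE\pi=\EE\lambda=\Id/3$, $\EE_\ell a=b/2$ and $\EE_pb=a/2$. Hence $\EE a^2=\EE b^2=2\EE ab=\frac13\langle\cC B,B\rangle$. By polarization,
\begin{equation}\label{eq:K}
\EE\,\partial_B\xi=\tfrac43(1-\cC)B,\qquad\tfrac43\langle(1-\cC)B,B\rangle=2\,\EE(|u_B|^2+|w_B|^2).
\end{equation}

We call $\mu$ \emph{stable} if it is balanced and hypercontractive and $\|\cC\|<1$. If instead $\|\cC\|=1$, then $p$ and $\ell$ are almost surely eigenvectors of some nonzero $B\in\Sym$. Such a $B$ has a simple eigenvalue, with unit eigenvector $e$. So $(p\cdot e)^2,(\ell\cdot e)^2\in\{0,1\}$ almost surely, and we say that $\mu$ \emph{splits}.

Let $\mu$ be stable. By \eqref{eq:K} and the implicit function theorem, each density $\rho\in C(\cF)$ near $1$ is balanced by $g(\rho)=e^{B(\rho)}$, with $B(\rho)\in\Sym$ smooth and $B(1)=0$. The derivative of $B(\rho)$ at $1$ in the direction $\langle\xi,A\rangle$ is $\cB A$, where
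\[ \cB=-\tfrac34(1-\cC)^{-1}\cC. \]

\begin{lemma}\label{lem:max}
Let $\mu$ be stable, and let $\Theta$ be a smooth real function of the densities near $1$ in $C(\cF)$. Suppose that $\Theta(\rho)\le\Theta(1)$ whenever $\Psi_\mu(\rho)=0$. Then the derivative of $\Theta$ at $1$ vanishes in every direction $\langle\xi,A\rangle$.
\end{lemma}

\begin{proof}
Assume $\Theta(1)=0$, fix $N>0$, and put $G=\Theta+N\Theta^2$. Let $\|\cdot\|$ be the norm of the Sobolev space $W^{2,2}(\cF)$, a Hilbert algebra that embeds compactly in $C(\cF)$. On a small closed ball of densities around $1$ in this norm, $G\le0$ at the zeros of $\Psi_\mu$. By weak compactness,
\[ j\Psi_\mu(\rho)-G(\rho)+\|\rho-1\|^4 \]
has a minimizer $\rho_j$ on the ball, and the minimum is at most $0$. Hence every uniform limit point of the $\rho_j$ is a zero of $\Psi_\mu$, and $\limsup\|\rho_j-1\|^4\le\limsup G(\rho_j)\le0$. So $\rho_j$ is eventually interior, and \eqref{eq:super} gives $\Delta G(\rho_j)\le O(\|\rho_j-1\|^2)$. In the limit,
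\[ \Delta\Theta(1)+2N\sum_i\big(d\Theta(1)[\xi_i]\big)^2\le0. \]
Now let $N\to\infty$.
\end{proof}

With $J=\Id-\lambda$, let $\Pi_\ell X=JXJ-\frac12\tr(JX)J$. This is the orthogonal projection of the symmetric matrices onto the span of $\zeta$ and $\zeta'=pq^T+qp^T$, and it depends only on $\ell$. Define $\Pi_p$ dually, and put $\cT_\ell A=\frac12\EE_\ell[\langle\zeta,A\rangle\zeta]$. The formulas for $\partial_B$ give
\[ \Pi_\ell\partial_B\zeta=\langle B,\zeta'\rangle\zeta'=2\Pi_\ell B-\langle B,\zeta\rangle\zeta, \]
and therefore
\begin{equation}\label{eq:T}
\Pi_\ell\,\EE_\ell\,\partial_B\zeta=2(\Pi_\ell-\cT_\ell)B=2(1-\cT_\ell)\Pi_\ell B.
\end{equation}

\begin{lemma}\label{lem:gap}
Let $\mu$ be stable. Then almost surely $\cC$ commutes with $\Pi_\ell$ and $\|\cT_\ell\|<1$. Moreover $\|\cC\|\le2/3$.
\end{lemma}

\begin{proof}
Let $h$ be a bounded function of the line. By Lemmas \ref{lem:ent} and \ref{lem:id}, each entry of $\EE[\rho h\zeta^{g(\rho)}]$ vanishes at the zeros of $\Psi_\mu$. Lemma \ref{lem:max} gives
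\[ \EE_\ell\big[\langle\xi,A\rangle\zeta+\partial_{\cB A}\zeta\big]=0\qquad(A\in\Sym). \]
Since $\langle\xi,A\rangle=\frac12\langle\zeta,A\rangle-\frac32\langle\lambda,A\rangle$ and $\EE_\ell\zeta=0$, the first term is $\cT_\ell A$. By \eqref{eq:T}, $\cT_\ell(1-2\cB)=-2\Pi_\ell\cB$. That is,
\[ \cT_\ell=\Pi_\ell\cdot3\cC(2+\cC)^{-1}. \]
Hence $\|\cT_\ell\|<1$. Since $\cT_\ell$ is symmetric, $\Pi_\ell$ commutes with $3\cC(2+\cC)^{-1}$, and so with $\cC$. Dually, $\Pi_p$ commutes with $\cC$.

The range of $\Pi_\ell\Pi_p$ is $\RR\zeta$, so $\zeta$ is an eigenvector of $\cC$. So is $\zeta^*$, and they share an eigenvalue $t$ because $\langle\zeta,\zeta^*\rangle=1$. Their span contains $\xi$, $3\pi-\Id$ and $3\lambda-\Id$. Thus $t$ is a function of $p$ and also a function of $\ell$. Then $Q_\mu(t-\EE t)=-\operatorname{Var}t$, so $t$ is constant. From $\cC\xi=t\xi$ we get $\cC^2=t\cC$. As $\tr\cC=2$, this gives $\|\cC\|=2/\operatorname{rank}\cC$, which is at most $2/3$ because it is less than $1$.
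\end{proof}

\begin{lemma}\label{lem:dense}
Let $\mu$ be stable. A polynomial $f(p,\ell)$, even in each argument, that vanishes almost surely vanishes on all of $\cF$.
\end{lemma}

\begin{proof}
Passing to the marginal, we may assume that $\mu$ lives on $\cF$. By Lemma \ref{lem:gap}, the stable measures on $\cF$ form a weakly compact set. So some stable $\nu$ and some point $p_0$ maximize the upper semicontinuous quantity $\nu(p=p_0)$. If $\rho$ is near $1$ and $\Psi_\nu(\rho)=0$, then the image of $\rho\nu$ under $g(\rho)$ is stable. Hence Lemma \ref{lem:max} applies to $\Theta(\rho)=\int_{p=p_0}\rho\,d\nu$. With Lemma \ref{lem:id} it gives
\[ 0=\int_{p=p_0}\xi\,d\nu=\tfrac12\nu(p=p_0)\,(3p_0p_0^T-\Id). \]
So the law of $p$ has no atoms, for any stable measure.

Partition the points into sets $S_i$ of $\mu$-measure at most $\eta$. Hypercontractivity gives $\sum_i\|\EE_\ell1_{S_i}\|_3^3\le\sum_i\mu(S_i)^2\le\eta$. Hence the conditional law of $p$ given $\ell$ almost surely has no atoms. The dual statements hold too.

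It follows that $f$ vanishes on the whole circle $p\perp\ell$ for almost every $\ell$. The average of $f^2$ over that circle is a polynomial in $\ell$ which vanishes almost surely. It therefore vanishes on the circle $\ell\perp p$ for infinitely many $p$, and so on the whole sphere.
\end{proof}

\begin{lemma}\label{lem:trivial}
Let $\mu$ be a stable measure on $T\cF$ with $u,w$ square integrable. Then $u=u_M$ almost surely, for some fixed $M$.
\end{lemma}

\begin{proof}
Let $\DD=\RR[\varepsilon]/(\varepsilon^2)$. An element of $T\cF$ is an orthonormal pair $\tilde p=p+\varepsilon u$, $\tilde\ell=\ell+\varepsilon w$ in $\DD^3$. A tilde marks the objects built from this pair, so $\tilde\xi=\xi+\varepsilon\dot\xi$. The group $SL_3(\DD)$ acts by the same formulas as before, and $\Id+\varepsilon M$ adds the trivial deformation $(u_M,w_M)$. The algebraic identity \eqref{eq:T} holds over $\DD$.

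By \eqref{eq:K}, after adding a trivial deformation we have $\EE\tilde\xi=0$. The map $\tilde B\mapsto\EE\,\partial_{\tilde B}\tilde\xi$ on $\Sym\otimes\DD$ is invertible, since it is invertible modulo $\varepsilon$. So for densities $\rho\in C(\cF)$ near $1$ there is a smooth $\tilde B(\rho)$, vanishing at $1$, such that $\tilde g=e^{\tilde B(\rho)}$ satisfies $\EE[\rho\tilde\xi^{\tilde g}]=0$. By Lemma \ref{lem:dense}, $\cC$ and $\cB$ are invertible. Hence the derivative of $\tilde B(\rho)$ in the direction $\langle\xi,A\rangle$ has the form
\[ \tilde B=B+\varepsilon\mathcal NB,\qquad B=\cB A, \]
for a fixed linear map $\mathcal N$ on $\Sym$.

At the zeros of $\Psi_\mu$, Lemma \ref{lem:id} gives $\EE_\ell[\rho\tilde\zeta^{\tilde g}]=0$. As before, Lemma \ref{lem:max} shows that for almost every line and all $A\in\Sym$,
\[ \EE_\ell\big[\langle\xi,A\rangle\tilde\zeta+\partial_{\tilde B}\tilde\zeta\big]=0. \]
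Fix such a line and a unit vector $v\perp\ell$, and take $B=\ell v^T+v\ell^T$. Then $\Pi_\ell B=0$, and so $\Pi_\ell A=0$ by Lemma \ref{lem:gap}. Thus $\langle\xi,A\rangle$ is constant on our line, and the first term vanishes. The operator $1-\tilde\cT_\ell$ is invertible because $\|\cT_\ell\|<1$, so \eqref{eq:T} gives $\tilde\Pi_\ell\tilde B=0$. Also $\tilde\Pi_\ell(\tilde\ell v^T+v\tilde\ell^T)=0$ by definition. Subtracting,
\[ \Pi_\ell(wv^T+vw^T)=\Pi_\ell\,\mathcal N(\ell v^T+v\ell^T). \]
The matrix on the left sends $v$ to $w$. Apply both sides to $v$ and average over $v$. We obtain $w=W(\ell)$ almost surely, where $W$ is an odd polynomial tangent vector field on the sphere. Dually, $u=U(p)$.

By Lemma \ref{lem:dense} applied to its square, $U(p)\cdot\ell+W(\ell)\cdot p$ vanishes on every flag. The projective group is transitive on frames, so after subtracting a trivial deformation $U$ vanishes on the standard frame. If $U$ vanishes at two points then $W$ vanishes at the line joining them, and dually. Joins and intersections starting from the standard frame produce every rational point. So $U=0$ by continuity.
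\end{proof}

\parag{Passing to the limit.}
It remains to obtain a stable measure from finite ones.

\begin{lemma}\label{lem:unsplit}
Let $\mu_j$ be finitely supported on $\cF$, asymptotically hypercontractive and $o(1)$-diffuse. Along a subsequence there are densities $\rho_j$ with $\EE(\rho_j^4+\rho_j^{-4})\le3$, and balanced projective images $\nu_j$ of $\rho_j\mu_j$, such that $\nu_j$ is asymptotically hypercontractive and converges to a stable measure.
\end{lemma}

\begin{proof}
Put $b(\rho)=\EE(\rho^4+\rho^{-4})\ge2$, and let $\mathcal R_j$ be the compact set of densities for $\mu_j$ with $b\le3$. For $\rho\in\mathcal R_j$, $\nu=\rho\mu_j$ and any set $X$, H\"older's inequality gives
\begin{equation}\label{eq:compare}
\nu(X)\le2\mu_j(X)^{3/4},\qquad\mu_j(X)\le2\nu(X)^{4/5}.
\end{equation}
So for large $j$, Lemma \ref{lem:bal} provides a matrix $g=g(\rho)$ balancing $\nu$. By Lemma \ref{lem:ent}, $\Psi_{\mu_j}\ge-\eta_j$ on $\mathcal R_j$ for some positive $\eta_j\to0$. Let $\mathcal M_j\subset\mathcal R_j$ be the set where $\Psi_{\mu_j}\le\sqrt{\eta_j}$. Every choice of $\rho_j\in\mathcal M_j$ makes $\rho_j\mu_j$ asymptotically hypercontractive.

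Suppose the lemma fails. Then for every such choice, all limits of the balanced images split. So each $\rho\in\mathcal M_j$ has a unit vector $e$ for which the sets $S=\{\langle\pi^g,ee^T\rangle>\frac12\}$ and $T=\{\langle\lambda^g,ee^T\rangle>\frac12\}$ satisfy
\begin{equation}\label{eq:split}
\langle\xi^g,ee^T\rangle\approx1_S-1_T,\qquad2\EE_\ell1_S\approx1-1_T,\qquad2\EE_p1_T\approx1-1_S.
\end{equation}
Here expectations are for $\nu$, and the errors are $o(1)$ in $L^2(\nu)$, uniformly in $\rho$. The last two relations come from \eqref{eq:approx}. They give $\nu(S),\nu(T)=\frac13+o(1)$. No flag lies in $S\times T$.

We claim that there are essentially only boundedly many pairs $(S,T)$. Let $\nu',S',T'$ come from another element of $\mathcal M_j$. By \eqref{eq:split},
\[ \nu'(T\setminus T')=2\nu'\big((S'\setminus S)\times(T\setminus T')\big)+o(1). \]
Hypercontractivity then gives $\nu'(T\setminus T')\le8\nu'(S'\setminus S)^2+o(1)$. Dually, $\nu(S'\setminus S)\le8\nu(T\setminus T')^2+o(1)$. By \eqref{eq:compare}, the numbers $x=\mu_j(T\setminus T')$ and $y=\mu_j(S'\setminus S)$ satisfy
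\[ x\le O(y^{6/5})+o(1),\qquad y\le O(x^{6/5})+o(1). \]
So if $\mu_j(S\triangle S')$ is below a small absolute constant, then both $\mu_j(S\triangle S')$ and $\mu_j(T\triangle T')$ are $o(1)$. By Theorem \ref{th:Dud} there are an absolute $N$, positive numbers $\gamma_j\to0$, and for each $j$ functions $\chi_1,\dots,\chi_N$ bounded by $1$, such that every $\rho\in\mathcal M_j$ has
\[ \|\langle\xi^g,ee^T\rangle-\chi_i\|_{L^2(\nu)}\le\gamma_j\quad\text{for some }i. \]
For that $i$ we have $|\int\chi_i\,d\nu|\le\gamma_j$ and $|\int\chi_i\xi^g\,d\nu|\ge\frac23-o(1)$.

The function $\psi(x)=(x^2+\gamma_j^2)^{1/2}$ is convex, with $\psi''\ge1/(3\gamma_j)$ on $[-\gamma_j,\gamma_j]$. Let $\rho$ minimize
\[ \Theta(\rho)=\Psi_{\mu_j}(\rho)/\eta_j+(2N+2)\,b(\rho)-\sum_i\psi\big(\EE[\chi_i\rho]\big) \]
over $\mathcal R_j$. Comparison with $\rho=1$ gives $\Psi_{\mu_j}(\rho)/\eta_j+(2N+2)(b(\rho)-2)\le2N$. So for large $j$ we have $\rho\in\mathcal M_j$ and $b(\rho)<3$. The minimum is interior, and $\Delta b\le40b\le120$. By \eqref{eq:super},
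\[ 0\le\Delta\Theta(\rho)\le120(2N+2)-\frac{4/9-o(1)}{3\gamma_j}, \]
which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:rigid}]
Suppose there are counterexamples $\mu_j$ with $\delta\to0$. Take $\nu_j$ from Lemma \ref{lem:unsplit} and carry the deformations along. Put $\eta=1/128$. By \eqref{eq:compare}, $\nu_j(u\ne u_M)>\eta$ for every $M$. So the minimum of $\max_S|u-u_M|$, over all $M$ and all subsets $S$ of the support with $\nu_j(S)\ge1-\eta$, is positive. After subtracting a trivial deformation and rescaling,
\begin{equation}\label{eq:norm}
\nu_j(|u|>1)\le\eta,\qquad\nu_j(|u-u_M|\ge1)>\eta\quad\text{for all }M.
\end{equation}

By \eqref{eq:approx}, the lines with $|\EE_\ell\zeta|\le\frac14$ have measure $1-o(1)$. On such a line $\EE_\ell(w\cdot p)^2\ge\frac38|w|^2$. Also $|w\cdot p|\le\min(|u|,|w|)$. If in addition $\EE_\ell1_{|u|>t}\le\frac14$, then $\frac38|w|^2\le t^2+\frac14|w|^2$, so $|w|\le3t$. By hypercontractivity, the lines with $\EE_\ell1_{|u|>t}>\frac14$ have measure at most $64\nu_j(|u|>t)^2+o(1)$. Hence
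\[ 64\,\nu_j(|w|>3t)\le\big(64\,\nu_j(|u|>t)\big)^2+o(1), \]
and dually. Since $64\eta=\frac12$, iteration shows that the limiting tails of $|u|$ and $|w|$ at $9^i$ decay doubly exponentially in $i$.

So the lifts of the $\nu_j$ to $T\cF$ have a weak limit point $\mu$ with $u,w$ square integrable. It is stable, and Lemma \ref{lem:trivial} gives $u=u_M$ almost surely. But \eqref{eq:norm} shows that the closed set $\{|u-u_M|\ge1\}$ has $\mu$-measure at least $\eta$. This is a contradiction.
\end{proof}

\section{Inverse theorems}\label{sec:inverse}

We first prove Theorem \ref{th:poly}, in a slightly stronger form.

\begin{proposition}\label{th:alg}
There are an absolute constant $C$ and number fields $K_{n,m}\subset\RR$ with the following property. For $t\ge2$, every $(1/t,t^C)$-sharp configuration $\cI$ with $n$ points and $m$ lines has at least $t^{-C}|\cI|$ flags in one $K_{n,m}$-plane.
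\end{proposition}

\begin{proof}
\emph{Reweighting.} Let $\mu_0$ be uniform on $\cI$, and let $\|\cdot\|$ be the $L^{3/2}$ norm for the uniform probability measure on $\pts$ or on $\lines$. For $H\ge1$ put
\[ \Lambda(H)=\max\Big\{\int F(p)G(\ell)\,d\mu_0:\ 0\le F,G\le H,\ \|F\|,\|G\|\le1\Big\}\ge1. \]
The set $\{F>a\}$ has relative size at most $\min(1,a^{-3/2})$. Integrating \eqref{eq:ST} over level sets gives
\[ \Lambda(H)\le C_0t(1+\log H)^2+2C_0H^2t^{-C}. \]
Fix a small absolute $\gamma>0$. If $C$ is large, this bound shows that
$\Lambda(H/\gamma)\le(1+\gamma)\Lambda(H)$ for some $H=\gamma^{-i}\le t^{O_\gamma(1)}$. Let $F,G$ attain $\Lambda(H)$. After increasing them we have $\|F\|=\|G\|=1$. Put $\mu=FG\mu_0/\Lambda(H)\le H^2\mu_0$, and let $\mu_F,\mu_G$ be the probability measures on $\pts,\lines$ proportional to $F^{3/2},G^{3/2}$. For $[0,1]$-valued $f(p)$ and $g(\ell)$, testing $\Lambda(H/\gamma)$ with multiples of $Ff$ and $Gg$ gives
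\[ \int fg\,d\mu\le(1+\gamma)\max(\|f\|_{L^{3/2}(\mu_F)},\gamma)\max(\|g\|_{L^{3/2}(\mu_G)},\gamma). \]
The choice $f=1-\sqrt\gamma\,1_S$, $g=1$ yields $\mu_F(S)\le\mu(S)+O(\sqrt\gamma)$ for all $S\subset\pts$, and similarly for $\mu_G$. So $\mu$ is $O(\gamma^{1/3})$-hypercontractive. It is also $H^2t^{-C}$-diffuse. We choose $\gamma$ and then $C$ so that Proposition \ref{th:rigid} applies. Both bounds remain valid for any other configuration with the same incidence graph.

\emph{Algebraicity.} Represent $n$ points and $m$ lines by vectors $p_i,\ell_j$, forming an element of $\RR^{3(n+m)}$. Apply Theorem \ref{th:cells} to the polynomials $p_i\cdot\ell_j$, $\det(p_i,p_j,p_k)$, $|p_i\times p_j|^2$ and $|\ell_i\times\ell_j|^2$. Choose an algebraic point in each piece, and let $K_{n,m}$ be generated by all their coordinates.

Let $V$ be the piece containing our configuration. All its members consist of distinct points and lines with the same incidences and the same frames. Call an \emph{invariant} any ratio of two nonzero homogeneous coordinates of some $p_i$ with respect to a frame among the points. The invariants are finitely many analytic functions on $V$. So there is a tangent vector, at some member of $V$, along which every nonconstant invariant has nonzero derivative.

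This tangent vector is a deformation. By Proposition \ref{th:rigid} it is trivial on a set $S$ of points with $\mu(S)\ge1/2$. The invariants formed within $S$ have derivative zero, so they are constant on $V$. Since $\mu$ is diffuse, $S$ contains a frame. Hence, in our original configuration, $S$ is projectively equivalent to its copy at the algebraic point of $V$, and so lies in a $K_{n,m}$-plane. At least $|\cI|/(2H^2)$ flags have their point in $S$. In all but at most $m$ of them the line contains two points of $S$, and so belongs to the plane. For large $C$ this leaves at least $t^{-C}|\cI|$ flags.
\end{proof}

Two lemmas remove the dependence of the field on $n$ and $m$. Write $r(\cI)=|\cI|/|\lines|$ and $k(\cI)=|\cI|/|\pts|$ for the average degrees. A $(c,R)$-sharp configuration with $R\ge2C_0$ satisfies
\begin{equation}\label{eq:size}
c^3|\pts|\le r^2k\le8C_0^3|\pts|,\qquad c^3|\lines|\le rk^2.
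\end{equation}

\begin{lemma}\label{lem:cut}
For every $c>0$ there is $0<c'<1$ such that the following holds for all large $R$. A $(c,R)$-sharp configuration $\cI$ has $(c',c'R)$-sharp subsets $\cI_i$, no two sharing a point, which cover at least half of $\cI$ and satisfy $r(\cI_i)\le R/c'$ and $k(\cI_i)\le k(\cI)/c'$.
\end{lemma}

\begin{proof}
Move the points into $\RR^2$ and apply Theorem \ref{th:GK} with $D=\lfloor r/R\rfloor\ge1$. By \eqref{eq:size}, $D^2=O(|\pts|)$, so the points on the zero set carry $O(|\cI|/R)$ flags. Let $\cI_i$ consist of the flags with point in the $i$th cell. It has points $\pts_i$, lines $\lines_i$ and degrees $r_i,k_i$. Then
\[ |\pts_i|=O(|\pts|/D^2)=O_c(R^2k),\qquad\sum|\lines_i|\le2D|\lines|\le2|\cI|/R. \]
By H\"older's inequality, $\sum(|\pts_i||\lines_i|)^{2/3}=O_c(|\cI|)$. So the cells that are not $(c',R/100)$-sharp hold at most a fraction $O_c(c')+3/100$ of the flags, and we discard them.

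The others satisfy $r_i^2k_i=O_c(R^2k)$ by \eqref{eq:size}, so $k_i=O_c(k)$. Those with $r_i>R/c'$ have $k_i=O_c(c'^2k)$, and together hold $O_c(c'^2)|\cI|$ flags. Discard these too, and take $c'$ small.
\end{proof}

\begin{lemma}\label{lem:transfer}
For every $c>0$ there are $R,\theta>0$ such that the following holds for every number field $K\subset\RR$. Let $\cI$ be $(c,R)$-sharp. Suppose that for each line $\ell$, any four points $p$ with $(p,\ell)\in\cI$ have cross-ratio in $K$. Then one $K$-plane contains at least $\theta|\cI|$ flags of $\cI$.
\end{lemma}

\begin{proof}
Throughout, $R$ is large in terms of $c$.

\emph{An indecomposable part.} For nonempty $\cJ\subset\cI$, let $e=|\cJ|/|\cI|$, and let $s$ be the sum of the relative sizes in $\pts$ and $\lines$ of its point set and line set. Choose $\cJ$ to maximize $f=(e-C_0s/R)/s^{7/6}$. Comparison with $\cI$ gives $f\ge1/3$, and \eqref{eq:ST} gives $f\le C_0c^{-1}s^{1/6}$. So $e\ge\theta$ for some $\theta=\theta(c)>0$.

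Call a set $\Gamma$ of points and lines \emph{closed} if it contains the join of any two of its points and the intersection of any two of its lines. Split $s=s_1+s_2$ into the parts inside and outside $\Gamma$. An element outside $\Gamma$ is incident to at most one element of $\Gamma$, so at most $s_2|\cI|/R$ flags of $\cJ$ cross between the parts. By maximality,
\[ \frac{s_2}R\ge f\,(s^{7/6}-s_1^{7/6}-s_2^{7/6})\ge fs_2(s^{1/6}-s_2^{1/6})\ge\frac{s_1s_2}{36}. \]
So $s_2=0$ or $s_1\le36/R$. By \eqref{eq:ST}, a closed set containing $\Omega_c(|\cI|)$ flags of $\cJ$ therefore contains all of $\cJ$.

Three lines cannot cover the points of $\cJ$, so these include a frame. Choose coordinates in which this frame is rational and all the points of $\cJ$ lie in $\RR^2$. Let $\sigma$ be an automorphism of $\CC$ fixing $K$. We show that $\sigma$ fixes every point and line of $\cJ$. This proves the lemma, since only the elements of $K$ are fixed by all such $\sigma$.

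\emph{Lifting to $\RR^3$.} By the hypothesis on cross-ratios, for each line $\ell$ of $\cJ$ there is a complex projective isomorphism $g_\ell:\ell\to\sigma(\ell)$ with $g_\ell(p)=\sigma(p)$ whenever $(p,\ell)\in\cJ$. Let $z_1(p),\dots,z_4(p)$ be the real coordinates of $\sigma(p)\in\CC^2$. For each $j$, lift $p$ to $(p,z_j(p))\in\RR^3$, and lift $\ell$ to the graph of the $j$th real coordinate of $g_\ell$. That coordinate is a ratio of polynomials of degree at most two.

Partition the lifted points by a polynomial $F_j(x,y,z)$ of degree at most $D$, using Theorem \ref{th:GK}. A lifted line either lies in the surface $F_j=0$, or meets it in $O(D)$ points and enters $O(D)$ cells. Apply Theorem \ref{th:ST} to the original points and lines of each cell and use H\"older's inequality. The number of flags whose lifted point lies in a cell is
\[ O\big(D^{-1/3}(|\pts||\lines|)^{2/3}+|\pts|+D|\lines|\big). \]
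Discard these flags, and then the $O(D|\lines|)$ remaining flags whose lifted line is not in the surface. Discard also those whose lifted point has $\partial_zF_j=0$. Since $F_j$ is squarefree, these points lie over a plane curve of degree $O(D^2)$. After doing this for all four $j$, discard the flags at points with at most $3D$ flags left. For a suitable $D=D(c)$, at least half of $\cJ$ remains.

\emph{Finding a projective map.} Let $p$ be a remaining point. Near the lifts of $p$ the four surfaces are graphs. Together they define an analytic map $\phi$ from a neighborhood of $p$ in $\RR^2$ to $\CC^2$, which equals $g_\ell$ along each remaining line through $p$. Write
\[ \phi(p+v)=\sigma(p)+Av+A_2(v)+O(|v|^3), \]
with $A$ a complex $2\times2$ matrix and $A_2$ quadratic. If $v$ is the direction of a remaining line $\ell$, then
\[ g_\ell(p+tv)=\sigma(p)+\frac{tAv}{1+\beta_vt},\qquad A_2(v)=-\beta_vAv \]
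for some $\beta_v\in\CC$. The lines $\sigma(\ell)$ are distinct, so $A$ is invertible. The cubic form $\det(v,A^{-1}A_2(v))$ vanishes in at least four directions, hence identically. Thus $A_2(v)=-\beta(v)Av$ for a linear form $\beta$. The projective transformation
\[ g_p(p+v)=\sigma(p)+\frac{Av}{1+\beta(v)} \]
therefore agrees with $g_\ell$ on all the remaining lines through $p$.

Let $h_j\in\RR(x,y)$ be the $j$th real coordinate of $g_p$. The function $F_j(x,y,h_j)$ has a numerator of degree at most $3D$ which vanishes on more than $3D$ lines, so it is zero. As $F_j$ has at most $D$ roots in the field $\RR(x,y)$, there are at most $D^4$ different maps $g_p$.

So one projective map $g$ agrees with $\sigma$ on $\Omega_c(|\cI|)$ flags of $\cJ$. The real points and lines on which they agree form a closed set, which must then contain $\cJ$. In particular $g$ fixes the rational frame, so $g$ is the identity.
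\end{proof}

\begin{proposition}\label{th:one}
For every $c>0$ there are $R,\theta>0$ and a number field $K\subset\RR$ such that every $(c,R)$-sharp configuration $\cI$ has at least $\theta|\cI|$ flags in one $K$-plane.
\end{proposition}

\begin{proof}
Below, $c_1,c_2$ and all the fractions depend only on $c$, and $R$ is chosen large in terms of them. Lemma \ref{lem:cut} gives $(c_1,c_1R)$-sharp subsets $\cI_i\subset\cI$ with no common points. For each $i$, the dual lemma gives $(c_2,c_1c_2R)$-sharp subsets $\cI_{ij}\subset\cI_i$ with no common lines. Both average degrees of $\cI_{ij}$ are $O_c(R)$. By \eqref{eq:size}, it has at most $N=O_c(R^3)$ points and lines. Let $K$ be the compositum of the fields $K_{n,m}$ with $n,m\le N$.

By Proposition \ref{th:alg}, a fraction $\Omega_c(1)$ of each $\cI_{ij}$ lies in a $K$-plane. Fix $i$ and take the union of these parts over $j$. Each line belongs to only one part, so the union satisfies the hypothesis of Lemma \ref{lem:transfer}. Hence a fraction $\Omega_c(1)$ of $\cI_i$ lies in a $K$-plane.

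Now take the union of these new parts over $i$. Each point belongs to only one of them, so the lines joined to it have their cross-ratios in $K$. The dual of Lemma \ref{lem:transfer} finishes the proof.
\end{proof}

\recall{Theorem \ref{th:main}}{For every $\eta>0$ there are a number field $K\subset\RR$ and a constant $C$ such that at most $C$ $K$-planes contain all but at most $\eta\,m^{2/3}n^{2/3}+C(m+n)$ of the incidences of any $n$ points and $m$ lines.}

\begin{proof}
Take $R,\theta,K$ from Proposition \ref{th:one} with $c=\eta$. While more than $\eta\,m^{2/3}n^{2/3}+R(m+n)$ incidences are uncovered, they form an $(\eta,R)$-sharp configuration, and one more $K$-plane covers a fraction $\theta$ of them. By Theorem \ref{th:ST}, this stops after $O_\eta(1)$ steps.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:rich}]
Choose $\lceil cn^2/r^3\rceil$ rich lines and $r$ flags on each. This configuration is $(c^{1/3},R)$-sharp, where $R\to\infty$ with $r_0$. By Proposition \ref{th:one}, a plane over a fixed number field $K_c$ contains a fraction $\Omega_c(1)$ of its flags. Inequality \eqref{eq:ST} holds here with $\pts$ the set of all $n$ points. For large $r_0$ it shows that the plane contains a fraction $\Omega_c(1)$ of the points and of the chosen lines.
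\end{proof}

\section{Applications}

We restate and prove the two remaining corollaries.

\recall{Corollary \ref{th:GAP}}{Suppose that, along a sequence $N\to\infty$, the set $A_N^2$ has at least $c|A_N|^4/r^3$ $r$-rich lines, where $r\to\infty$ and $r=o(|A_N|)$. Then the $\QQ$-span $V$ of the $\alpha_i$ is a subfield of $K_c$.}

\begin{proof}
Suppose that, for a field $F$, some $F$-plane contains $\Omega(|A_N|^2)$ points of $\pts=A_N^2$ for each large $N$ in the sequence. Then some row gives a subset of $A_N$ of positive density with all cross-ratios in $F$. By Theorem \ref{th:FK} it contains a set $a+t\{0,1,2,\alpha_2,\dots,\alpha_d\}$. So $0,1,2,\alpha_i$ have cross-ratio in $F$ for $i\ge2$, and $V\subset F$. By Corollary \ref{th:rich}, this applies to $F=K_c$.

Now let $F=\{s\in\RR:sV\subset V\}$, which is a number field contained in $V$. Let $\cI$ be the configuration from the proof of Corollary \ref{th:rich}. A line with slope outside $F\cup\{\infty\}$ meets $V^2\cong\QQ^{2d}$ in an affine subspace of dimension less than $d$. Cut $[-N,N]^{2d}$ into $D^{2d}$ equal cubes. Such a line meets $O_d(D^{d-1})$ of them. By Theorem \ref{th:ST} in each cube and H\"older's inequality, these lines carry
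\[ O_d\big(D^{-2/3}(|\pts||\lines|)^{2/3}+|\pts|+D^{d-1}|\lines|\big) \]
flags. This is less than $|\cI|/2$ when $D$ and then $N$ are large. The other flags satisfy the hypothesis of the dual of Lemma \ref{lem:transfer}. By that lemma and \eqref{eq:ST}, the first paragraph applies to $F$. So $V=F$.
\end{proof}

\recall{Corollary \ref{th:LW}}{For every $B$ there are $K$, $k_0$ and $\theta$ as follows. If $n^2$ points have $k$ projections of size at most $B\sqrt k\,n$, with $k_0\le k\le n^2/k_0$, then after an affine transformation at least $\theta n^2$ points and $\theta k$ directions are defined over the number field $K$.}

\begin{proof}
The lines through the points in the $k$ directions number at most $Bk^{3/2}n$ and give $kn^2$ flags. This configuration is $(B^{-2/3},R)$-sharp, where $R\to\infty$ with $k_0$. By Proposition \ref{th:one} and \eqref{eq:ST}, a $K$-plane contains $\Omega_B(kn^2)$ of the flags and $\Omega_B(n^2)$ of the points.

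The directions in which the plane contains just one of our lines account for at most $n^2+k^2\le2kn^2/k_0$ of its flags. Every direction carries $n^2$ flags in all. So in $\Omega_B(k)$ directions the plane contains two parallel lines, and hence their point at infinity. In particular it contains the line at infinity. Map it to the standard $K$-plane, and compose with an element of $GL_3(K)$ that returns the line at infinity to its place. The resulting map is affine.
\end{proof}

\end{document}
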